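\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calB}{{\mathcal{B}}}
\newcommand{\calD}{{\mathcal{D}}}
\newcommand{\calE}{{\mathcal{E}}}
\newcommand{\calF}{{\mathcal{F}}}
\newcommand{\calG}{{\mathcal{G}}}
\newcommand{\calL}{{\mathcal{L}}}
\newcommand{\calM}{{\mathcal{M}}}
\newcommand{\calN}{{\mathcal{N}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calP}{{\mathcal{P}}}
\newcommand{\calT}{{\mathcal{T}}}
\newcommand{\calX}{{\mathcal{X}}}
\newcommand{\calY}{{\mathcal{Y}}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Def}{\operatorname{Def}}

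\begin{document}
\title[Topological invariance of arc spaces]{The space of convergent arcs of a surface singularity is a topological invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14E18, 14J17, 32S15, 32S25, 32S60}
\begin{abstract}
Fern\'andez de Bobadilla proved that the adjacencies between the families of arcs of a normal surface singularity depend only on its resolution graph. We prove that, over $\CC$, the graph determines the whole space of convergent arcs, up to a homeomorphism preserving all orders of contact with the exceptional divisor. We also prove that the singularities of the arc space are topological: up to smooth factors, the topological type of the Drinfeld--Grinberg--Kazhdan model at any non-constant formal arc depends only on the graph and on the orders of contact of the arc. In particular the local branches and the local intersection cohomology of the arc space are combinatorial invariants. The main step is a vanishing theorem which allows every wedge to be moved to first order, with an estimate.
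\end{abstract}

\maketitle

\section{Introduction}

Nash~\cite{Na} asked whether the irreducible families of arcs through a normal surface singularity $(X,O)$ correspond to the exceptional curves of its minimal resolution. Let $N_{E_u}$ be the set of arcs whose lifting to a resolution meets the exceptional curve $E_u$. The question is about \emph{adjacencies}, that is, inclusions of $N_{E_v}$ in the Zariski closure of $N_{E_u}$, and it is usually studied through one-parameter families of arcs, called \emph{wedges}. Fern\'andez de Bobadilla showed that an adjacency between essential curves is equivalent to the existence of one wedge with generic arc in $N_{E_u}$ and special arc transverse to $E_v$. Over $\CC$ this wedge can be taken convergent, with any prescribed convergent transverse special arc \cite[Theorem~A]{FdB}. He deduced that adjacencies depend only on the weighted dual graph \cite[Theorem~D]{FdB}.

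Nash's question was afterwards answered affirmatively by Fern\'andez de Bobadilla and Pe Pereira~\cite{FP}, and an algebraic proof was found by de Fernex and Docampo~\cite{dFD}. The two later results closest to ours are the following. Fern\'andez de Bobadilla, Pe Pereira and Popescu-Pampu~\cite{FPP} proved that adjacencies between arbitrary divisors over a smooth surface germ are combinatorial. Koll\'ar and N\'emethi~\cite{KN} described the connected components of the space of short holomorphic arcs in terms of the link. These theorems concern discrete data extracted from the space of arcs. Here we prove that the space itself, and its singularities, are topological.

We work over $\CC$. Let $\tilde X\to X$ be a good resolution, not necessarily minimal, with exceptional divisor $E$ and weighted dual graph $\calG$. The germ $X$ may be smooth. The \emph{type} of a non-constant arc through $O$ records the component or the node of $E$ met by its lifting, and the orders of contact with the one or two components passing there. The constant arc has a type of its own. The set of types depends only on $\calG$. Let $A(X)\subset\CC\{t\}^N$ be the space of convergent arcs through $O$, with the usual inductive limit topology.\\

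\noindent\textbf{Theorem A.}
{\em Let $(X,O)$ and $(X',O')$ be normal surface singularities, and fix an isomorphism between the weighted graphs of two good resolutions of them. Then there is a homeomorphism $A(X)\to A(X')$ which preserves the type of every arc.}\\

By~\cite{Ne} the theorem applies whenever the oriented links are homeomorphic. Since the resolutions are arbitrary, the types keep track of any given finite set of divisorial valuations and of all their multiples.

An infinite dimensional factor can hide much of the local topology, so we also want a finite dimensional statement. Grinberg and Kazhdan~\cite{GK} and Drinfeld~\cite{Dr} proved that the formal neighborhood of a non-constant arc $\gamma$ in the scheme of all arcs of $X$ is the product of an infinite dimensional formal disc and the completion of a finite dimensional germ $Y$. We recall in Section~\ref{models} a construction of such germs, which we call \emph{models} at $\gamma$. Their points are arcs, so they are partitioned by types. How models reflect the singularities of $X$ is largely an open question, see~\cite{Ch}; for general arcs of toric valuations see~\cite{BS}. For surfaces we prove:\\

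\noindent\textbf{Theorem B.}
{\em In the situation of Theorem A, let $\gamma$ and $\gamma'$ be non-constant formal arcs of the same type on $X$ and $X'$, and let $Y$ and $Y'$ be models at them. Then, for some $a,a'\geq0$, there is a homeomorphism of germs $Y\times\CC^a\to Y'\times\CC^{a'}$ which preserves types.}\\

No genericity is required of the arcs. Already for $X=X'$ the theorem says that the arc space is equisingular along the entire set of arcs of a given type. By looking only at which types occur in a model we obtain:\\

\noindent\textbf{Corollary C.}
{\em Let $\gamma$ be a non-constant convergent arc through $O$ and $\tau$ a type. The existence of a convergent wedge with special arc $\gamma$ and generic arc of type $\tau$ depends only on $\calG$, on $\tau$ and on the type of $\gamma$.}\\

For transverse $\gamma$ this is the principle of moving wedges on which Theorems A and D of~\cite{FdB} rest. Theorem B also determines finer invariants, such as the local intersection cohomology considered in~\cite{BNS}:\\

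\noindent\textbf{Corollary D.}
{\em The graph $\calG$ and the type of $\gamma$ determine the number of irreducible components of a model $Y$ at $\gamma$, their codimensions in $Y$, the local intersection cohomology of each of them, and the codimension in $Y$ of the set of arcs of each type.}\\

In Theorem B one cannot replace ``homeomorphism'' by ``isomorphism'' (Remark~\ref{moduli}). Theorem A is proved for convergent arcs only; we do not know its analogue for formal arcs with the product topology.

The proof in~\cite{FdB} turns a wedge into a branched cover of $X$ and changes the complex structure of the cover. This treats one wedge at a time, whereas we have to move all arcs at once and continuously. We use instead an infinitesimal form of that idea. In Section~\ref{terminology} we join the two resolutions by holomorphic families. In Section~\ref{models} we construct models in families, and in Section~\ref{strata} we stratify them. In Section~\ref{moving} we show that every wedge can be moved to first order, with an estimate on the motion of the points where its arcs meet $E$. By curve selection this gives a regularity condition for the stratification, and Theorem B follows in Section~\ref{local} from an isotopy lemma. In Section~\ref{global} we deduce Theorem A by a back-and-forth argument. The corollaries are proved in Section~\ref{applications}.

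\section{Terminology}
\label{terminology}

A resolution is \emph{good} if the preimage $E$ of $O$ is a normal crossing divisor with smooth components $E_i$. Its graph is weighted by genera and self-intersections. We write $\tilde\gamma$ for the lifting of a non-constant arc $\gamma$. Arcs with $\gamma(0)\neq O$ are given one additional type.

Embed $X$ in $\CC^N$ and fix a small closed ball around $O$. Let $A_n$ be the compact space of holomorphic maps from $\{|t|<1/n\}$ to the part of $X$ in this ball which send $0$ to $O$, with the topology of locally uniform convergence. The space $A(X)$ is the direct limit of the $A_n$, and each compact subset of it lies in some $A_n$.

A \emph{family} with graph $\calG$ is a holomorphic submersion $p:\calM\to S$ of complex manifolds, with a relative normal crossing divisor $\calE=\bigcup\calE_i$ proper over $S$, whose fibres $(\calM_s,\calE_s)$ are good resolutions of normal germs $X_s$. Their graphs are identified with $\calG$ in a locally constant way. Only the germ of $\calM$ along $\calE$ matters. A single resolution is a family over a point. The next lemma goes back to Laufer~\cite{La}.

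\begin{lema}
\label{connected}
An invariant of good resolutions with graph identified with $\calG$ is constant if it is locally constant in every family.
\end{lema}
\begin{proof}
Let $\calM_i\to\CC$ be the deformation of $(\tilde X,E_i)$ to the normal bundle of $E_i$. At a node choose coordinates with $E_i=\{x_i=0\}$ and $E_j=\{x_j=0\}$. Then $(x_i/s,x_j)$ and $(x_i,x_j/s)$ are relative coordinates on $\calM_i$ and $\calM_j$. Identifying them at every node we get a family whose fibre at $1$ is $\tilde X$ and whose fibre at $0$ is a holomorphic plumbing of line bundles.

Such a plumbing is given by a pointed curve with a line bundle for each vertex, and by a coordinate and a trivialisation at each marked point. Two coordinates, or two trivialisations, differ by a factor $e^g$ and are joined using $e^{sg}$. Finally, all pointed curves of given genus and number of points, with a line bundle of given degree, occur in one holomorphic family over a connected manifold. Locally over this manifold the coordinates and trivialisations can be chosen holomorphically.
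\end{proof}

Locally over $S$ a family can be contracted \cite{Ri}, \cite{KS}. This means that, after shrinking $\calM$ and taking for $S$ a small ball, there is a proper map $\pi:\calM\to\calX$ over $S$ onto a Stein space $\calX\subset\CC^N\times S$, with $\pi_*\calO_\calM=\calO_\calX$, which sends $\calE$ onto $\{O\}\times S$ and is an isomorphism elsewhere. (No further curve is contracted, because the classes of the contracted curves of a fibre are independent, and the components of $\calE_s$ already span the second homology of a tubular neighborhood.) The fibre $\calX_s$ need not be normal, but its normalisation $X_s\to\calX_s$ is a homeomorphism, so both have the same arcs. From now on all families are of this form.

Let $D=\{|t|<r\}$, and let $B$ be the Banach algebra of functions continuous on $\overline D$ and holomorphic in $D$. A \emph{disc}, or \emph{$r$-disc}, is a map $\overline D\to\calX$ with coordinates in $B$ and image in one fibre. Discs carry the uniform topology. The type of a disc is that of its germ at $0$. A disc is \emph{regular} if it is holomorphic near $\overline D$ and its boundary avoids $O$. A map from a locally compact space to $A(X_s)$ is continuous if and only if it is locally a continuous family of $r$-discs for some $r>0$.

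\section{Finite dimensional models}
\label{models}

This section is an analytic and relative version of the constructions of~\cite{GK} and~\cite{Dr}. Product decompositions of this kind for spaces of discs were predicted in~\cite{KN}.

\subsection{Frames}

\begin{definition}
A frame is a pair $(\ell,J)$ of holomorphic maps $\ell=(f_1,f_2):\calX\to\CC^2$ and $J:\calX\to\CC$ for which there are holomorphic vector fields $\xi_1,\xi_2$ on $\calM$, tangent to $\calE$ and to the fibres of $p$, with $\xi_i(f_j)=\delta_{ij}J$. It is adapted to a regular disc $\gamma$ if $J\gamma:=J\circ\gamma$ has no zero on $\partial D$.
\end{definition}

Where $J\neq0$, the map $\ell$ is a local isomorphism on each fibre.

By negative definiteness there is a divisor $F=\sum a_i\calE_i$, with all $a_i>0$, such that $-F$ is $\pi$-ample. After replacing $F$ by a multiple and shrinking, we fix a finite dimensional space $V$ of sections of $\calO(-F)$ which generates $\calO(-F)$ and embeds each component of each $\calE_s$ in projective space. The elements of $V$ are functions on $\calX$. Adding their products with the coordinates of $\CC^N$, we may assume that their differentials span the relative cotangent space at every point outside $\calE$.

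\begin{lema}
\label{frames}
Let $\gamma$ be a regular disc in $\calX_{s_0}$ and let $f_1,f_2\in V$ be general. Write $\operatorname{div}f_k=F+H_k$ and $\calD=\calE+H_1+H_2$. Then:
\begin{enumerate}
\item $\calD$ has relative normal crossings near $\calE_{s_0}\cup\tilde\gamma(\overline D)$, and $f_1/f_2$ is non-constant on each component of $\calE_s$ for $s$ near $s_0$;
\item $\ell=(f_1,f_2)$ is part of a frame adapted to $\gamma$, with $\xi_1,\xi_2$ tangent to $\calD$;
\item $\tilde\gamma(0)\notin H_1\cup H_2$.
\end{enumerate}
\end{lema}
\begin{proof}
Properties (1) and (3) follow from Bertini's theorem. At a given point of $\gamma(\partial D)$, the vanishing of the relative form $f_1f_2\,df_1\wedge df_2$ is a proper complex algebraic condition on $(f_1,f_2)$. As $\partial D$ has real dimension one, for a general pair the form vanishes nowhere on $\gamma(\partial D)$. The relative vector fields $\partial/\partial f_i$ are meromorphic. The functions $J$ for which both fields $J\,\partial/\partial f_i$ are holomorphic and tangent to $\calD$ form a coherent ideal on $\calX$, whose zero set misses $\gamma(\partial D)$. Take a general global section of it.
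\end{proof}

The following is a form of Tougeron's implicit function theorem.

\begin{lema}
\label{theta}
Given a frame, there is a holomorphic map $\Theta(z,w)$ with values in $\calX$, defined near $\calX\times\{0\}$ in $\calX\times\CC^2$ and compatible with the projection to $S$, such that
\[\Theta(z,0)=z,\qquad \ell(\Theta(z,w))=\ell(z)+J(z)^2w.\]
It lifts to $\calM$, and it multiplies $J$ and the local equations of the $\calE_i$ by units.
\end{lema}
\begin{proof}
Put $\xi=w_1\xi_1+w_2\xi_2$. It is also a derivation of $\calO_\calX=\pi_*\calO_\calM$. For small $w$ solve, on $\calM$ or on $\calX$, the system
\[\frac{dz}{d\theta}=\frac{J(z_0)}{u}\,\xi(z),\qquad\frac{du}{d\theta}=\frac{(\xi J)(z)}{u},\qquad z(0)=z_0,\quad u(0)=1.\]
Along a solution $J(z)=J(z_0)u$, and so $d\ell(z)/d\theta=J(z_0)^2w$. Set $\Theta(z_0,w)=z(1)$. The assertion on the $\calE_i$ holds because $\xi$ is tangent to them.
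\end{proof}

\subsection{Slices}

Let $\gamma$ be a regular disc in $\calX_{s_0}$ with an adapted frame. Let $d$ be the number of zeros of $J\gamma$ in $D$, and let $m\geq2d$. For a disc $\beta$ near $\gamma$, let $q_\beta$ be the monic polynomial with the same zeros as $J\beta$, and set
\[Q_\beta=t^{m-2d}q_\beta^2.\]
Choose maps $c_s$ from a neighborhood of $\overline D$ to $\CC^2$, holomorphic in $(s,t)$, with $c_{s_0}=\ell\gamma$. Unless we say otherwise $c_s=\ell\gamma$ for all $s$. Consider the finite dimensional manifold
\[\calP=\{(s,c_s+P):P\in\CC[t]^2,\ \deg P<m\}\subset S\times B^2\]
near $y_0=(s_0,\ell\gamma)$. For a point of $\calP$, the restriction of $c_s+P$ to a thin annulus around $\partial D$ has a unique lifting through $\ell$ to $\calX_s$ which is close to $\gamma$. The \emph{slice} $\calY\subset\calP$ is the analytic subspace defined by the vanishing of the negative Laurent coefficients of the coordinates of this lifting. Thus the points $y\in\calY$ are the discs $\gamma_y$ near $\gamma$ whose projection lies in $\calP$. They are regular, and we write $Q_y$ for $Q_{\gamma_y}$.

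\begin{prop}
\label{chart}
A neighborhood of $\gamma$ in the space of discs is homeomorphic over $S$ to a neighborhood of $(y_0,0)$ in $\calY\times B^2$. The disc with coordinates $(y,h)$ has projection $\ell\gamma_y+Q_yh$, and has the same type as $\gamma_y$.
\end{prop}
\begin{proof}
Send $(y,h)$ to $\beta=\Theta(\gamma_y,Q_yh/(J\gamma_y)^2)$. By Lemma~\ref{theta} this disc has the stated projection and type, and $Q_\beta=Q_y$. Conversely, given $\beta$ in $\calX_s$, Weierstrass division gives $\ell\beta-c_s=P+Q_\beta h$ with $\deg P<m$. The disc $\Theta(\beta,-Q_\beta h/(J\beta)^2)$ projects to $c_s+P$, so it is a point $y\in\calY$, and $Q_y=Q_\beta$. Both constructions are continuous. They are mutually inverse because a disc near $\gamma$ is determined by $s$ and by its projection, as one sees on $\partial D$.
\end{proof}

Let $b$ run over $0$ and the zeros of $J\gamma$, and choose small discs $D_b$ centred at these points, with disjoint closures. Factor $Q_\beta=\prod Q_{\beta,b}$ according to the position of the roots. Let $\calY_b$ be the slice of $\gamma|_{\overline D_b}$ for the same frame and for the degree $\deg Q_{\gamma,b}$.

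\begin{prop}
\label{factor}
Restricting to the $D_b$ and taking the first coordinate of Proposition~\ref{chart} gives a homeomorphism of germs from $\calY$ to the fibre product of the $\calY_b$ over $S$.
\end{prop}
\begin{proof}
The map sends $P$ to its remainders modulo the $Q_{y,b}$. Conversely, let $y_b=(s,\ell\gamma+P_b)\in\calY_b$. The $Q_{y_b}$ are coprime, so there is a unique $P$ of degree less than $m$ with $P\equiv P_b$ modulo $Q_{y_b}$ for all $b$. The map $\ell\gamma+P$ lifts over each $\overline D_b$ by Proposition~\ref{chart}, and over the rest of $\overline D$ because $J\gamma\neq0$ there. This gives a continuous inverse.
\end{proof}

\subsection{Models of an arc}

Now let $S$ be a point.

\begin{definition}
A model at a non-constant convergent arc $\gamma$ is the germ at $y_0$ of a slice $Y$, for any frame with $J\gamma\not\equiv0$, any $m\geq2d$, and a disc $D$ so small that $J\gamma$ has no zero in $\overline D\setminus\{0\}$.
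\end{definition}

\begin{prop}
\label{DGK}
The formal neighborhood of $\gamma$ in the space of all arcs of $X$ is the product of the completion $\hat Y$ and an infinite dimensional formal disc. Any two models at $\gamma$ become isomorphic, preserving types, after multiplication by smooth germs.
\end{prop}
\begin{proof}
Let $(R,\mathfrak m)$ be a local $\CC$-algebra with residue field $\CC$ and $\mathfrak m$ nilpotent, and let $\Def(R)$ be the set of deformations of $\gamma$ over $R[[t]]$. As $\ell$ is \'etale at the generic point of $\gamma$, a deformation of $\ell\gamma$ has a unique lifting over $R((t))$, given by Taylor's formula. Hence $\hat Y(R)$ consists of the $\beta\in\Def(R)$ such that $\ell\beta-\ell\gamma$ is polynomial of degree less than $m$. Weierstrass preparation and division hold in $R[[t]]$, so the formulas in the proof of Proposition~\ref{chart} give a functorial bijection $\Def(R)=\hat Y(R)\times\mathfrak m[[t]]^2$. This is the first assertion.

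Fix a second frame, and let $Y_M$ be its model of degree $M$. The first coordinate of Proposition~\ref{chart} is a map $\rho:Y_M\to Y$ preserving types. It is a morphism of analytic germs, since Weierstrass polynomials and remainders are given by contour integrals, and its completion is $\hat Y_M\subset\Def\to\hat Y$. It suffices to show that $\rho$ is smooth for large $M$.

On first order deformations, the surjection $\Def\to\hat Y$ depends only on a finite jet in $t$. The retraction $\Def\to\hat Y_M$ does not change this jet if $M$ is large. So $\rho$ is surjective on Zariski tangent spaces. Let $R'\to R$ be a small extension, let $a\in\hat Y_M(R)$, and let $b'\in\hat Y(R')$ lift $\rho(a)$. By the first assertion $a$ lifts to $\Def(R')$, and then, by retracting, to some $a'\in\hat Y_M(R')$. The liftings $\rho(a')$ and $b'$ differ by a tangent vector, so we can correct $a'$ to obtain $\rho(a')=b'$.
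\end{proof}

\begin{remark}
\label{formal}
Let $\gamma$ be a non-constant formal arc. The functions $J$ of all frames have no common zero outside $O$, so some frame has $d=\operatorname{ord}J\gamma<\infty$. Truncate $\tilde\gamma$ modulo $t^n$ in local coordinates of $\tilde X$. For large $n$ we get a convergent arc $\gamma_n$ of the same type, and $\ell\gamma-\ell\gamma_n=(J\gamma_n)^2w$ with $w\in t^{n-2d}\CC[[t]]^2$. The arcs $\gamma$ and $\Theta(\gamma_n,w)$ have the same projection and agree to high order, so they are equal by the uniqueness in Hensel's lemma. The map $\Theta(\cdot,w)$ is the identity modulo $t$, hence invertible. It preserves types and identifies the formal neighborhoods of $\gamma_n$ and $\gamma$. By a model at $\gamma$ we mean a model at such a $\gamma_n$. Thus it is enough to prove Theorem B for convergent arcs.
\end{remark}

\section{Stratification of the slices}
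\label{strata}

Let $\gamma$ be a regular disc in a family, with a frame satisfying (1) and (2) of Lemma~\ref{frames}, and let $\calY$ be a small representative of a slice. The \emph{marked points} of a disc $\beta$ near $\gamma$ are $0$ and the points of $\tilde\beta^{-1}(\calD)$, that is, the zeros of $t\cdot f_1\beta\cdot f_2\beta$. The \emph{pattern} of $\beta$ is the unordered list of the pairs $(\operatorname{ord}_bf_1\beta,\operatorname{ord}_bf_2\beta)$ at the marked points $b$, the pair at $0$ being distinguished. The \emph{weight} $\wt(\beta)$ is the order at $0$ of $\tilde\beta^*F$. It depends only on the type.

\begin{lema}
\label{nobubbles}
\begin{enumerate}
\item If $\beta\to\gamma$ through discs with the pattern of $\gamma$, then $\tilde\beta\to\tilde\gamma$ uniformly. Eventually $\tilde\beta$ and $\tilde\gamma$ have the same orders of contact with the branches of $\calD$ at corresponding marked points, and in particular the same type.
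\item Suppose that $\tilde\gamma(0)\notin H_1\cup H_2$ and that $0$ is the only marked point of $\gamma$. Then $\wt(\beta)\leq\wt(\gamma)$ for $\beta$ near $\gamma$, with equality if and only if $\beta$ has the pattern of $\gamma$.
\end{enumerate}
\end{lema}
\begin{proof}
(1) No marked point splits, so the maps $f_1\beta/f_2\beta:\overline D\to\PP^1$ converge uniformly. We only need to work near a point $b$ with $\gamma(b)=O$. Over a neighborhood of $O$, the map $(\pi,f_1/f_2)$ to $\calX\times\PP^1$ is proper with finite fibres. The preimage of a small neighborhood of the image of $\tilde\gamma(b)$ is therefore a disjoint union of small open sets. For $\beta$ close to $\gamma$, the lifting $\tilde\beta$ maps a fixed small disc around $b$ into this union. Looking at the boundary of the small disc, we see that it maps it into the piece containing $\tilde\gamma(b)$. This proves convergence, and the rest is Hurwitz's theorem.

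(2) Each $f_k\beta$ has exactly $\wt(\gamma)$ zeros in $D$, and vanishes at $0$ to order at least $\wt(\beta)$. This gives the inequality, and shows that equality forces the pattern. The converse follows from (1).
\end{proof}

The \emph{strata} of $\calY$ are the connected components of the sets of points with a given pattern. These finitely many sets are differences of analytic sets, so the strata form a locally finite semianalytic partition. Lemma~\ref{nobubbles}~(1) applies at every point of $\calY$, so the type is constant on each stratum.

Let $\calT=T_\calM(-\log\calD)$, and let $\calT_{rel}$ be the kernel of the surjection $dp:\calT\to p^*T_S$. A \emph{logarithmic variation} of $\gamma_y$ is a section $\zeta$ of $\tilde\gamma_y^*T_\calM$ such that $dp(\zeta)$ is constant and such that, near each marked point $b$,
\[\zeta+\dot b\,\partial_t\tilde\gamma_y\quad\text{is a section of }\tilde\gamma_y^*\calT\]
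for some number $\dot b$, which is required to vanish for $b=0$.

For $h\in B^2$ the section
\begin{equation}
\label{correction}
\zeta_h=\frac{Q_y}{J\gamma_y}\,(h_1\xi_1+h_2\xi_2)
\end{equation}
is a logarithmic variation with $dp(\zeta_h)=0$, $d\ell(\zeta_h)=Q_yh$ and all $\dot b=0$. Moreover
\begin{equation}
\label{splitting}
T_sS\times B^2=T_y\calP\oplus(0\times Q_yB^2).
\end{equation}

\begin{prop}
\label{tangent}
Each stratum $\Sigma$ is a complex submanifold of $\calP$, and $\Sigma\to S$ is a submersion. A vector of $T_y\calP$ is tangent to $\Sigma$ if and only if it equals $(dp(\zeta),d\ell(\zeta))$ for a logarithmic variation $\zeta$. In that case $\dot b$ is the derivative of the marked point $b$ along the vector.
\end{prop}
\begin{proof}
The maps $\overline D\to\calM$ which are continuous, and holomorphic in $D$, form a complex Banach manifold, whose tangent space at $\tilde\gamma_y$ is the space of sections of $\tilde\gamma_y^*T_\calM$ of the same class \cite[Theorem~1.1]{Fo}. Those lying in a fibre of $p$ form a submanifold, as $p$ is a submersion. Consider such maps near $\tilde\gamma_y$, together with a point $b'$ near each marked point $b$, with $b'=0$ for $b=0$. For each branch $\{x=0\}$ of $\calD$ at $\tilde\gamma_y(b)$, require the pull-back of $x$ to vanish at $b'$ to the order $\operatorname{ord}_b(x\circ\tilde\gamma_y)$. These are finitely many conditions on jets. They are independent, because the equations of the branches are part of a system of relative coordinates. So they define a Banach manifold $\calB$. Differentiating them, we see that its tangent space is the space of logarithmic variations.

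The map $(p,\ell):\calB\to S\times B^2$ and its differential are injective. By (\ref{correction}) and (\ref{splitting}) the map is transverse to $\calP$. Hence the preimage of $\calP$ is a finite dimensional manifold, injectively immersed in $\calP$. By Lemma~\ref{nobubbles}~(1) it is mapped homeomorphically onto a neighborhood of $y$ in $\Sigma$. Finally, a vector of $T_sS$ lifts to a section of $\tilde\gamma_y^*\calT$, and subtracting a suitable $\zeta_h$ from it we get a vector tangent to $\Sigma$.
\end{proof}

\section{Moving wedges to first order}
\label{moving}

We keep the notation of Section~\ref{strata}. Let $u\mapsto y(u)$ be a holomorphic map from a small disc $\Delta$ to $\calY$. It defines a wedge $\alpha(t,u)=\gamma_{y(u)}(t)$, whose arcs may lie in different fibres and need not be centred at $O$. Let $\Sigma$ be the stratum of $y=y(0)$, and $\Sigma'$ the stratum of $y(u)$ for small $u\neq0$. We freely shrink $\Delta$ and replace $u$ by a power of $u$. Thus the marked points of $y(u)$, for $u\neq0$, are given by distinct holomorphic functions $t_0=0,t_1,\dots,t_n$ on $\Delta$. We say that $t_i$ and $t_j$ are in the same \emph{cluster} if $t_i(0)=t_j(0)$. Let $\delta(u)$ be the maximum of $|t_i(u)-t_j(u)|$ over all such pairs.

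\begin{prop}
\label{key}
Let $v_0\in T_y\Sigma$. After replacing $u$ by a power, there is a holomorphic family $v(u)\in T_{y(u)}\calP$ with $v(0)=v_0$ such that, for $u\neq0$, the vector $v(u)$ is tangent to $\Sigma'$ and the derivatives $\dot t_i$ of the marked points along it satisfy
\[\dot t_i-\dot t_j=O(\delta(u))\quad\text{whenever $t_i$ and $t_j$ are in the same cluster.}\]
\end{prop}

The proof has three parts: we resolve the wedge, prove a vanishing theorem for its normal sheaf, and push a section of this sheaf down. The vanishing is of the kind familiar from the deformation theory of stable maps of genus zero.

\begin{proof}
\textbf{Part I.} We enlarge $D$ slightly, without adding marked points. Blow up points over $u=0$ until $\pi^{-1}\circ\alpha$ is holomorphic and the graphs of the $t_i$ are disjoint. Then apply semistable reduction over $\Delta$. We obtain a smooth surface $W$, a proper modification $\sigma:W\to D\times\Delta$ which is an isomorphism over $u\neq0$, and a holomorphic lifting $\varphi:W\to\calM$ of $\alpha$. The fibre $W_0$ over $u=0$ is reduced, and its union $G$ with the strict transforms of the graphs has normal crossings. Being a modification between smooth surfaces, $\sigma$ is a composition of blow-ups of points. So $W_0$ consists of a copy $C_0$ of $D$, on which $\varphi=\tilde\gamma_y$, and of smooth rational curves $C_1,\dots,C_e$. We number them so that each $C_k$ meets $C_0\cup\dots\cup C_{k-1}$ in exactly one point.

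Let $\calL$ be the line bundle of vector fields on $W$ which are tangent to $G$ and annihilate $u$. Since $\varphi^{-1}(\calD)\subset G$, the differential of $\varphi$ maps $\calL$ to $\varphi^*\calT_{rel}$. It is injective as a map of sheaves, since the arcs of the wedge are not constant. Put
\[\calN=\varphi^*\calT_{rel}/\calL,\qquad\calN'=\varphi^*\calT/\calL.\]
There is an exact sequence, whose last term is free,
\begin{equation}
\label{normal}
0\to\calN\to\calN'\to\varphi^*p^*T_S\to0.
\end{equation}

\textbf{Part II.} We claim that
\begin{equation}
\label{vanishing}
H^1(W,\calN)=H^1(W,\calN(-C_0))=0.
\end{equation}

First let $C=C_k$ with $k\geq1$. We show that $\calN|_C$ is generated by global sections at the generic point of $C$. If $\varphi(C)$ is a point, $\calN|_C$ is a quotient of a trivial bundle. Otherwise $C$ maps onto a component $E_i$ of a fibre of $\calE$. If $x$ is a local equation of $E_i$, the field $x\partial_x$ defines a global section of $\calT_{rel}|_{E_i}$, which generates the kernel of $\calT_{rel}|_{E_i}\to T_{E_i}$. The composition $\calL|_C\to\varphi^*T_{E_i}$ is generically an isomorphism, since $C\to E_i$ is non-constant and we are in characteristic $0$. So $x\partial_x$ generates $\calN|_C$ generically. In both cases $\calN|_C$ is a sum of a torsion sheaf and of line bundles of non-negative degree on $\PP^1$. Hence
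\begin{equation}
\label{oneline}
H^1(C_k,\calN\otimes\calO_{C_k}(-1))=0\qquad(k\geq1).
\end{equation}

The functor $\Phi(\calF)=R^1\sigma_*(\calN\otimes\calF)$ is right exact on coherent sheaves, because the fibres of $\sigma$ have dimension at most one. Let $\calF_k=\calO_W(-C_0-\dots-C_k)$. Then $\calF_{k-1}/\calF_k=\calO_{C_k}(-1)$, so $\Phi(\calF_k)\to\Phi(\calF_{k-1})$ is onto by (\ref{oneline}). The map $\Phi(\calF_0)\to\Phi(\calO_W)$ is onto as well, since $\sigma$ is finite on $C_0$. But $\calF_e=u\calO_W$. Thus multiplication by $u$ is surjective on the coherent sheaf $\Phi(\calO_W)$, which is supported in $\{u=0\}$. By Nakayama's lemma this sheaf is zero. Then $\Phi(\calF_e)=0$, and therefore $\Phi(\calF_0)=0$. As $D\times\Delta$ is Stein, this proves (\ref{vanishing}).

\textbf{Part III.} Let $\zeta_0$ be the logarithmic variation corresponding to $v_0$. It is holomorphic on the enlarged disc, because $d\ell(\zeta_0)$ is. Choose a polynomial $\eta_0(t)$ taking the value $\dot b$ at each marked point $b$ of $y$. Then $\omega_0=\zeta_0+\eta_0\,\partial_t\tilde\gamma_y$ is a section of $\varphi^*\calT$ over $C_0$.

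By (\ref{normal}) and the first vanishing in (\ref{vanishing}), the constant vector $dp(\zeta_0)$ lifts to a global section of $\calN'$. On $C_0$ this section differs from the class of $\omega_0$ by a section of $\calN|_{C_0}$. The latter extends to $W$, by the second vanishing and the right exactness of $H^1(W,\cdot)$. So the class of $\omega_0$ extends to a section of $\calN'$ on $W$ with constant image in $T_S$. Represent it on an open cover by sections $\omega_a$ of $\varphi^*\calT$. Then
\[\omega_a-\omega_{a'}=g_{aa'}\,\partial_t\varphi,\]
where the fields $g_{aa'}\partial_t$ form a cocycle with values in $\calL$.

If $g\partial_t$ is a local section of $\calL$, then $g$ is its value on the function $t-t_i(u)$, whose divisor is supported in $G$. Hence $g$ is holomorphic and divisible by $t-t_i(u)$, for each $i$. Choose one representative in each cluster, taking $t_0$ in its own, and let $\Pi(t,u)$ be the product of the $t-t_i(u)$ over the representatives. The factors have disjoint zero sets, so $g_{aa'}\in\Pi\calO_W$. Since $H^1(W,\calO_W)=0$, we can write $g_{aa'}=\eta_a-\eta_{a'}$ with $\eta_a\in\Pi\calO_W$. The expressions $\omega_a-\eta_a\partial_t\varphi$ then agree on overlaps.

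On $C_0$ we have $\omega_a-\omega_0=g_a\partial_t\tilde\gamma_y$, with $g_a\partial_t$ a section of $\calL|_{C_0}$. So there the common value is $\zeta_0+g\,\partial_t\tilde\gamma_y$, where $g=\eta_0+g_a-\eta_a$ is a holomorphic function of $t\in D$ with $g(0)=0$. Define
\[\zeta=\omega_a-(\eta_a+g(t))\,\partial_t\varphi.\]
Then $dp(\zeta)$ is constant. The map $d\ell(\zeta)=d\ell(\omega_a)-(\eta_a+g)\partial_t(\ell\circ\alpha)$ is holomorphic on $W$, hence on $D\times\Delta$, and for $u=0$ it equals $d\ell(\zeta_0)$. For $u\neq0$, the section $\zeta$ is a logarithmic variation of $\gamma_{y(u)}$, and $\dot t_i$ is the value of $\eta_a+g$ on the strict transform of the graph of $t_i$. Thus
\[\dot t_i=g(t_i(u))+O\big(|\Pi(t_i(u),u)|\big)=g(t_i(u))+O(\delta(u)),\]
and $\dot t_0=0$. This gives the estimate.

Finally, let $v(u)$ be the component of $(dp(\zeta),d\ell(\zeta))$ in $T_{y(u)}\calP$ for the splitting (\ref{splitting}). It is holomorphic in $u$, and $v(0)=v_0$. It is obtained by subtracting from $\zeta$ a variation of the form (\ref{correction}), which does not change the $\dot t_i$. Proposition~\ref{tangent} ends the proof.
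\end{proof}

\section{On the singularities of the space of arcs}
\label{local}

We recall Bekka's form of the first isotopy lemma~\cite{Be}. Consider a locally closed subset of a smooth manifold, with a locally finite partition into smooth submanifolds satisfying the frontier condition. The partition is \emph{(c)-regular} if each stratum $\Sigma$ is the zero set of a smooth function $\rho\geq0$, defined near $\Sigma$, with the following property:
\begin{enumerate}
\item[(c)] near $\Sigma$, the function $\rho$ is a submersion on every other stratum $\Sigma'$, and if $y_n\in\Sigma'$ tends to $y\in\Sigma$, then every limit of the spaces $\ker d_{y_n}(\rho|_{\Sigma'})$ contains $T_y\Sigma$.
\end{enumerate}
The isotopy lemma says that a smooth map to a Euclidean space which is proper on a (c)-regular stratified set, and is a submersion on each stratum, is topologically trivial on that set, by a homeomorphism preserving the strata.

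\begin{theo}
\label{conic}
Let $\calY$ be as in Section~\ref{strata}, and let $y$ be a point of a stratum $\Sigma$. There are a neighborhood $U$ of $y$ in $\Sigma$ and a compact partitioned space $\Lambda$ such that a neighborhood of $y$ in $\calY$ is homeomorphic to $U\times\cone(\Lambda)$, over $S$ and preserving strata. Here $\cone(\Lambda)$ is the open cone, and $\Sigma$ corresponds to its vertex. In particular $\calY\to S$ is topologically trivial near $y$, preserving types.
\end{theo}
\begin{proof}
\textsc{Step 1: the function $\rho$.} Let $r_1,\dots,r_n$ be the zeros of $t\cdot f_1\gamma_{y'}\cdot f_2\gamma_{y'}$, repeated according to multiplicity, for $y'$ near $y$. Group them according to the nearest marked point $b$ of $y$, and let $\bar r_b$ be the mean of the group of $b$. The symmetric functions of the $r_i$ are integrals over $\partial D$, so they extend holomorphically to $\calP$. Hence so do the sums $p_{b,k}=\sum(r_i-\bar r_b)^k$, taken over the group of $b$. Let $g_1,\dots,g_l$ be equations of $\calY$, and put
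\[\rho=\sum_b\sum_{k=2}^n|p_{b,k}|^{2\,n!/k}+\sum_j|g_j|^2.\]
These germs agree along $\Sigma$, and define a real analytic function near $\Sigma$ whose zero set is $\Sigma$. On $\calY$ it is a homogeneous real polynomial of degree $2\,n!$ in the differences $r_i-\bar r_b$, and it is positive unless all of them vanish.

\textsc{Step 2: property} (c). The strata, the critical set of $\rho|_{\Sigma'}$ and the graph of $\ker d(\rho|_{\Sigma'})$ are subanalytic. By curve selection it is enough to check (c) along a real analytic curve $y(u)$ with $y(0)\in\Sigma$ and $y(u)\in\Sigma'\neq\Sigma$ for $u>0$. Complexify the curve and apply Proposition~\ref{key} to a vector $v_0$ tangent to $\Sigma$ at $y(0)$. By homogeneity $\rho(y(u))$ is comparable to $\delta(u)^{2\,n!}$, and the estimate of the proposition gives $d\rho(v(u))=O(\rho)$.

For real $u>0$ let $v_1(u)=u\,dy/du$. This vector is tangent to $\Sigma'$ and tends to $0$, and $d\rho(v_1)/\rho$ tends to the order of $\rho(y(u))$, which is positive. So $\rho|_{\Sigma'}$ is a submersion along the curve, and
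\[v(u)-\frac{d\rho(v(u))}{d\rho(v_1(u))}\,v_1(u)\]
lies in $\ker d(\rho|_{\Sigma'})$ and tends to $v_0$. This proves (c).

\textsc{Step 3: conclusion.} As $\Sigma\to S$ is a submersion, there is a local holomorphic retraction $\mu$ of $\calP$ onto $\Sigma$ over $S$. Choose a small ball $U$, a small $\epsilon$ and a neighborhood $T$ of $y$ in $\calY$ such that $(\mu,\rho):T\to U\times[0,\epsilon)$ is proper. By (c) we may assume that this map is a submersion on each stratum of $T\setminus\Sigma$. In particular these strata have larger dimension than $\Sigma$.

The frontier condition follows by descending induction on $\dim\Sigma$. Indeed, let $y\in\overline{\Sigma'}$ with $\Sigma'\neq\Sigma$. By induction $\overline{\Sigma'}\cap(T\setminus\Sigma)$ is a union of strata of $T\setminus\Sigma$. Its image in $U\times(0,\epsilon)$ is then open, closed and non-empty, so it is everything. Thus $U\subset\overline{\Sigma'}$, and $\Sigma\subset\overline{\Sigma'}$ because $\Sigma$ is connected.

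So the stratification is (c)-regular, and the isotopy lemma gives a trivialisation $T\setminus\Sigma\cong U\times(0,\epsilon)\times\Lambda$ of $(\mu,\rho)$. Since $(\mu,\rho)$ is proper on $T$ and $\rho^{-1}(0)=U$, it extends to a homeomorphism $T\cong U\times\cone(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Remark~\ref{formal} we may assume that the arcs are convergent. Call two models \emph{equivalent} if they satisfy the conclusion of the theorem. By Proposition~\ref{DGK} all models at one arc are equivalent. Blowing up a node of $E$ only renames the types, and a sequence of such blow-ups, determined by the type, makes the liftings meet $E$ at smooth points. So we assume that the type is that of contact $a$ with a single component $E_i$.

Let $\gamma_s$ be a holomorphic family of arcs of this type in a family $\calM\to S$. We show that the class of the model at $\gamma_s$ is constant near any $s_0\in S$. For general $f_1,f_2\in V$, the quotient $f_2/f_1$ restricts to a coordinate on $E_i$ at $\tilde\gamma_{s_0}(0)$. Near that point the relative form
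\[df_1\wedge df_2=f_1^2\,\frac{df_1}{f_1}\wedge d\Big(\frac{f_2}{f_1}\Big)\]
then vanishes only on $\calE$. Take $D$ small, and form the slice $\calY$ of $\gamma_{s_0}$ using $c_s=\ell\gamma_s$. For $s$ near $s_0$ the map $\ell$ is a local isomorphism along $\gamma_s(\overline D\setminus\{0\})$. So the germ of the fibre $\calY_s$ at $(s,c_s)$ does not change when $D$ is made smaller, and as a set partitioned by types it is a model at $\gamma_s$. The points $(s,c_s)$ have the same pattern, so they lie in one stratum. By Theorem~\ref{conic} these germs are all homeomorphic, preserving types.

On a fixed resolution, in coordinates with $E_i=\{x_2=0\}$, an arc of our type has the form $(x_1(t),t^ae^{g(t)})$. Interpolating $x_1$ and $g$ linearly, and using that $E_i$ minus the nodes is connected, we see that all arcs of this type have equivalent models. Their class is thus an invariant of the resolution. It is locally constant in families, because a family $\gamma_s$ always exists locally. Lemma~\ref{connected} ends the proof.
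\end{proof}

\section{On the space of convergent arcs}
\label{global}

We fix a family over a small ball $S$, and let $\calA$ be the set of non-constant convergent arcs through $O$ in its fibres. In this section $K$ denotes a locally compact separable metric space and $L$ a closed subset. A map $K\to\calA$ is continuous if it is locally a continuous family of $r$-discs for some $r>0$. We put $I=[0,1]$, and call a homotopy \emph{admissible} if the type is constant along each of its tracks.

We construct the homeomorphism of Theorem A on larger and larger compact sets. This is the back-and-forth method used by Sakai~\cite{Sa} for direct limits of Hilbert cubes; the additional work consists in preserving the types. We use that analytic sets, open balls of Banach spaces and their finite products are absolute neighborhood retracts (ANR).

\subsection{Extending homotopies}

\begin{definition}
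A space $Z$ partitioned by types has the extension property if, for all $K$ and $L$, every continuous map $(K\times\{0\})\cup(L\times I)\to Z$ which is admissible on $L\times I$ extends to an admissible homotopy $K\times I\to Z$.
\end{definition}

By exhaustion it is enough to treat compact $K$. It is also enough to extend over a neighborhood of $L$, since one can then multiply the time by a cut-off function. Hence the property passes to open subsets. It also passes to retracts, if the retraction preserves types, and to products with an ANR on which the type does not depend. The next lemma is proved like Hanner's theorem that a local ANR is an ANR.

\begin{lema}
\label{hanner}
A space covered by open sets with the extension property has the extension property.
\end{lema}
\begin{proof}
Let $K$ be compact. Subdividing $I$ and treating the subintervals in turn, we may assume that $L$ is a union of compact sets $L_1,\dots,L_n$ such that the tracks over $L_j$ lie in one open set $Z_j$ of the cover. Suppose that the homotopy has been extended over a compact neighborhood $T$ of $L_1\cup\dots\cup L_{j-1}$. Over a small compact neighborhood $T'$ of $L_j$, all the values defined so far lie in $Z_j$. Apply the extension property of $Z_j$ to the pair $(T',T'\cap(L\cup T))$, and continue with $T\cup T'$.
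\end{proof}

\begin{prop}
\label{HEP}
The set $\calA$ has the extension property.
\end{prop}
\begin{proof}
\textsc{Step 1.} We prove, by induction on the weight, that every regular disc $\gamma$, of any radius, has a neighborhood in the space of discs with the extension property. If $\wt(\gamma)=0$ the type is constant near $\gamma$, and a neighborhood is an ANR by Proposition~\ref{chart}.

Let $\wt(\gamma)>0$, and take a frame as in Lemma~\ref{frames}. By Theorem~\ref{conic} the slices $\calY_b$ of Proposition~\ref{factor} are locally trivial over $S$. So a neighborhood of $\gamma$ is a product $\calY_0\times R$, where $R$ is an ANR and the type depends only on the first factor. Moreover $\calY_0=U\times\cone(\Lambda)$. By Lemma~\ref{nobubbles}~(2), the points of $\calY_0\setminus U$ are regular discs of smaller weight. By induction and Proposition~\ref{chart}, each has a neighborhood in $\calY_0$ with the extension property. By Lemma~\ref{hanner} the space $\calY_0\setminus U$ has the property, and so does its retract $\Lambda$.

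It remains to treat $\cone(\Lambda)$, with radial coordinate in $[0,\infty)$. Let $K_0\subset K$ be the closed set sent to the vertex at time $0$. The vertex is the only point of its type, so the given tracks over $K_0$ are constant and the others avoid the vertex. Extend the $\Lambda$-coordinate over $(K\setminus K_0)\times I$. The radial coordinate is prescribed on the closed set $(K\times\{0\})\cup((L\cup K_0)\times I)$. Extend it to a non-negative function by Tietze's theorem, and add the distance to this closed set. The resulting homotopy is admissible, and it is continuous because $\Lambda$ is compact.

\textsc{Step 2.} By Step 1 and Lemma~\ref{hanner}, the regular $r$-discs lie in an open set $Z_r$ of the space of $r$-discs which has the extension property. Consider an extension problem in $\calA$ with $K$ compact. Along a track the weight is constant. By Lemma~\ref{nobubbles}~(2) and the compactness of $I$, for small $r$ no arc of the track returns to $O$ for $0<|t|\leq r$, so the track lies in $Z_r$. Hence $L$ is a union of compact sets $L_1,\dots,L_n$ such that the tracks over $L_j$ lie in $Z_{r_j}$. We take the $r_j$ so small that all the data are families of $r_j$-discs, and number them so that $r_1\geq\dots\geq r_n$. The proof of Lemma~\ref{hanner} now applies, since the discs constructed before the $j$-th step restrict to $r_j$-discs.
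\end{proof}

\subsection{Moving families of arcs to one fibre}

\begin{prop}
\label{push}
Let $s_1\in S$, and let $g:K\to\calA$ be a continuous map sending $L$ to the fibre over $s_1$. Then $g$ is admissibly homotopic, relative to $L$, to a map into that fibre.
\end{prop}
\begin{proof}
Assume first that $K$ is compact.

\textsc{Step 1.} We move a neighborhood of $L$ into the fibre. By Proposition~\ref{chart} and Theorem~\ref{conic}, the space of discs is trivial over $S$ near any regular disc, preserving types. Write $L$ as a union of compact sets $L_1,\dots,L_n$ such that $g(L_j)$ lies in such a product neighborhood of $r_j$-discs, with small radii $r_1\geq\dots\geq r_n$. For $j=1,\dots,n$ in turn, slide the $S$-coordinate to $s_1$, using a cut-off function which equals $1$ near $L_j$ and is supported close to $L_j$. Arcs already in the fibre do not move. In particular $g$ does not change on $L$, so at the $j$-th step a neighborhood of $L_j$ is still mapped to the $j$-th product neighborhood.

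\textsc{Step 2.} We deform the arcs of one fixed type into the fibre, keeping the fibre fixed. Their liftings vary continuously by Lemma~\ref{nobubbles}, so we may work in $\calM$. If they pass through a node, write them in relative coordinates along the node whose axes are the two branches of $\calE$, and move $s$ along the segment to $s_1$.

Otherwise they pass through the part $\calE_i^\circ$ of a component which is outside the nodes. Let $T$ and $N$ be its relative tangent bundle and its normal bundle. The space $\calE_i^\circ$, together with these bundles, is topologically trivial over $S$. For $z\in\calE_i^\circ$ choose a holomorphic germ $(\calM_s,z)\to(T_z\oplus N_z,0)$ which maps $\calE_s$ into $T_z$ and induces the identity on $T_z$ and on $N_z$. These conditions are convex, so a partition of unity gives a choice continuous in $z$. The germs are invertible, and they transport the arcs along the trivialisation.

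\textsc{Step 3.} By Lemma~\ref{nobubbles} the weight of $g$ is upper semicontinuous, hence bounded, and the type is locally constant where the weight is constant. Suppose that $g$ maps the closed set $L'=L\cup\{\wt>w\}$ into the fibre. By Step 1 we may assume that it also maps a neighborhood of $L'$ there. Step 2, applied on $\{\wt=w\}$, then defines a continuous admissible homotopy on $L\cup\{\wt\geq w\}$ which is stationary on $L'$. Extend it to $K$ by Proposition~\ref{HEP}. Descending induction on $w$ ends the compact case.

In general, exhaust $K$ by compact sets $K_n$, each in the interior of the next. Apply the compact case to $K_n$, relative to $K_{n-1}\cup(L\cap K_n)$, and extend the homotopy to $K$, relative to $L$, by Proposition~\ref{HEP}. The concatenation of these homotopies is eventually stationary on each compact set, and so it is continuous.
\end{proof}

\subsection{Extending embeddings}

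Fix $s_0,s_1\in S$. We write $o$ for the constant arc, and $K^*=K\setminus\{o\}$. Let $L\subset A(X_{s_0})$ be a compact set containing $o$. We call $f:L\to A(X_{s_1})$ an \emph{admissible embedding} if it is continuous and injective, it preserves types, and $f|_{L^*}$ is admissibly homotopic in $\calA$ to the inclusion. Then $f^{-1}:f(L)\to A(X_{s_0})$ is also an admissible embedding.

\begin{prop}
\label{embedding}
An admissible embedding $f$ of $L$ extends to an admissible embedding of any compact set $K\subset A(X_{s_0})$ containing $L$.
\end{prop}
\begin{proof}
By Propositions~\ref{HEP} and~\ref{push}, the map $f|_{L^*}$ extends to a map $g:K^*\to A(X_{s_1})$ which is admissibly homotopic to the inclusion. We modify $g$ three times, by admissible homotopies relative to $L^*$, working in the single surface $X_{s_1}$. Choose $r$ such that $f$ is a continuous family of $2r$-discs.

\textsc{Step 1: a uniform radius near $L^*$.} For $l\in L^*$ take a frame with $J\circ f(l)\not\equiv0$. There are arbitrarily small $\epsilon\in(0,r)$ such that $g$ is a continuous family of $\epsilon$-discs near $l$, and $J\circ f(l)$ has no zero with $0<|t|\leq\epsilon$ or with $|t|=r+\epsilon$. By Propositions~\ref{chart} and~\ref{factor}, the arc $f(l)$ has a neighborhood $\calY_0\times R$ among $(r+\epsilon)$-discs, with $R$ an ANR, and a neighborhood $\calY_0\times R'$ among $\epsilon$-discs, with $R'$ a ball of a Banach space. Restriction preserves the coordinate in $\calY_0$. Proceeding along an exhaustion of $L^*$, cover it by a locally finite sequence of compact sets $L_j$, each mapped into such a pair of neighborhoods, with $\epsilon_1\geq\epsilon_2\geq\cdots$.

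Suppose that $g$ is already a continuous family of $(r+\epsilon_j)$-discs on the union $T$ of $L^*$ and a closed neighborhood of $L_1\cup\dots\cup L_{j-1}$. Near $L_j$, extend the $R$-coordinate of $g|_T$. Together with the $\calY_0$-coordinate of $g$, it defines a family $g'$ of $(r+\epsilon_j)$-discs near $L_j$, equal to $g$ on $T$. As families of $\epsilon_j$-discs, $g$ and $g'$ differ only in the $R'$-coordinate. Interpolate this coordinate linearly, with a cut-off function which equals $1$ near $L_j$ and is supported close to $L_j$. This is an admissible homotopy relative to $T$, through discs of radius at least $\epsilon_j$, so the next step can be carried out. We take the supports locally finite. In the end $g$ is a continuous family of $r$-discs on a neighborhood of $L^*$.

\textsc{Step 2: continuity at $o$.} Let $\|\cdot\|$ be the supremum norm on $|t|\leq r$, with $O$ as origin. Choose a continuous function $e\geq0$ on $K$, vanishing only at $o$, with $\|f(l)\|<e(l)$ on $L^*$. Consider the condition that the arcs $t\mapsto g(k)(\lambda t)$ form a continuous family of $r$-discs of norm less than $e(k)$. By Step 1 it holds near $L^*$ for all $\lambda\in(0,1]$. Near any other point of $K^*$ it holds for all small $\lambda$. A partition of unity gives a continuous function $\lambda:K^*\to(0,1]$, equal to $1$ on $L^*$, for which it holds everywhere. Rescale $g$ by this function and put $g(o)=o$. Now $g$ is a continuous family of $r$-discs on all of $K$.

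\textsc{Step 3: injectivity.} We record the parameter $k$ in the position of the singular points of a reparametrisation. Choose continuous functions $a_n:K\to[0,1]$, for $n\geq1$, which vanish on $L$ and separate the points of the quotient $K/L$. Choose disjoint closed intervals $I_n$ of the circle $|t|=r/2$ which accumulate only at one point, lying outside all of them. Let $b_n:K\to I_n$ be the composition of $a_n$ with a homeomorphism $[0,1]\to I_n$. Put $\psi(t)=(1-t)\log(1-t)$ and
\[\chi_k(t)=t+c\,t\sum_{n\geq1}2^{-n}a_n(k)\,\psi\big(t/b_n(k)\big),\]
where $c>0$ is so small that $|\chi_k|<r$ on $|t|\leq r/2$. We have $\chi_k'(0)=1$, and $\chi_k(t)=t$ for $k\in L$. So $\hat g(k)=g(k)\circ\chi_k$ is a continuous extension of $f$, and letting $c$ go to $0$ gives an admissible homotopy to $g$.

If $a_n(k)=0$, the arc $\hat g(k)$ continues holomorphically across every point of $I_n$. If $a_n(k)\neq0$, it continues across every point of $I_n$ except $b=b_n(k)$. Indeed $g(k)$ is not constant, so if $g(k)\circ\chi_k$ were holomorphic at $b$, then $\chi_k$ would have a Puiseux expansion there. This is impossible, because $\chi_k(t)-\chi_k(b)$ is asymptotic to a non-zero multiple of $(t-b)\log(t-b)$. Hence the germ $\hat g(k)$ determines all the numbers $a_n(k)$. As $f$ is injective on $L$, the map $\hat g$ is injective on $K$.
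\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma~\ref{connected} it is enough to compare $A(X_{s_0})$ and $A(X_{s_1})$. Start with the admissible embedding of $\{o\}$. Apply Proposition~\ref{embedding} alternately to the embedding and to its inverse, so that after $2n$ steps both its domain and its image contain the compact sets $A_n$ of Section~\ref{terminology}. The union of these embeddings is a bijection $A(X_{s_0})\to A(X_{s_1})$ which preserves types. It and its inverse are continuous on every $A_n$, and therefore continuous.
\end{proof}

\section{Applications}
\label{applications}

\begin{proof}[Proof of Corollary C]
Let $Y$ be a model at $\gamma$, and let $Y_\tau$ be its set of points of type $\tau$. By Proposition~\ref{chart}, a wedge as in the statement gives a curve germ in $Y$ whose general point is in $Y_\tau$. Conversely, choose $Y$ as in Section~\ref{strata}, so that $Y_\tau$ is a union of strata. If $y_0$ is in its closure, there is a holomorphic curve through $y_0$ with general point in $Y_\tau$, and this curve is the required wedge. So the wedge exists if and only if $y_0\in\overline{Y_\tau}$. By Theorem B this condition depends only on $\calG$, on $\tau$ and on the type of $\gamma$.
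\end{proof}

\begin{proof}[Proof of Corollary D]
A homeomorphism of complex analytic germs maps irreducible components to irreducible components~\cite{GL}. It preserves dimensions, and it preserves intersection cohomology~\cite{GM}. With intersection cohomology normalised to start in degree $0$, none of the listed invariants changes when $Y$ is multiplied by $\CC^a$. Now apply Theorem B.
\end{proof}

\begin{remark}
\label{moduli}
The partitioned models have analytic moduli, even on a smooth surface. Blow up the origin of $\CC^2$, and then the four points of the exceptional curve given by lines $l_1,\dots,l_4$. The graph does not depend on the lines. Let $\gamma(t)=t^2v$ for a vector $v$ outside them, and let $\ell$ be the identity. The model $Y$ is the space of all polynomial perturbations of $\gamma$ of degree less than $m$. The closure in $Y$ of the set of arcs transverse to the curve obtained from $l_j$ consists of the perturbations with no constant term and with linear term in $l_j$. These are four hyperplanes of a pencil inside a linear subspace of $Y$. Their cross-ratio is that of the lines, and it is preserved by any analytic isomorphism which respects types, also after multiplying by $\CC^a$.
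\end{remark}

\end{document}
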